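\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb CP}
\newcommand{\dd}{\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\zb}{\bar z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
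\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Holonomy groups of harmonic maps]{Holonomy groups of harmonic maps from compact Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{harmonic maps, extended solutions, holonomy, spectral curves}
\subjclass[2020]{Primary 58E20; Secondary 53C43, 53C42, 34M60}

\begin{abstract}
The extended solution of a harmonic map from a compact Riemann surface has trivial monodromy in genus zero and abelian monodromy in genus one. The classifications of harmonic spheres and tori rest on these two facts. We study the monodromy in arbitrary genus. For harmonic maps into complex projective spaces and spheres, we show that it is described by one compact spectral curve and a short list of groups resembling Berger's list. For maps into a Grassmannian of $p$-planes, every irreducible constituent whose dimension exceeds a fixed multiple of $p^2$ has classical monodromy group.
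\end{abstract}

\maketitle

\section{Summary of results}

Let $\vp$ be a harmonic map from a compact Riemann surface of any genus into $\U(n)$. Its \emph{holonomy group} $\Hol(\vp)$ is the closure of the monodromy of its extended solution at a generic $\la\in S^1$. We show that this group is connected and is determined by any open piece of $\vp$ (Theorem \ref{group}). Its non-trivial irreducible constituents are parametrized by finitely many compact \emph{spectral curves} (Theorem \ref{spectral}).

Our main result is the classification in Theorems \ref{main} and \ref{abelian}. For a harmonic map into $\CP^{n-1}$, exactly one of the following holds.
\begin{enumerate}
\item[(1)] $\vp$ is isotropic, and $\Hol(\vp)$ is trivial.
\item[(2)] $\vp$ is non-isotropic and factors through a harmonic torus or a closed geodesic, and $\Hol(\vp)$ is a non-trivial torus.
\item[(3)] $\Hol(\vp)$ is non-abelian, and acts on all its non-trivial constituents through the same one of the groups
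\begin{gather*}
\U(m),\quad \SU(m),\quad \SO(m),\quad \Symp(m/2),\\
G_2,\quad \Spin(7),\quad \PSU(3),\quad \SU(2)^{\otimes3},\quad \SU(3)^{\otimes2}.
\end{gather*}
\end{enumerate}
In particular, if a closed minimal surface in $S^{n-1}$ has irreducible holonomy, that holonomy is $\SO(n)$, $G_2$ or $\PSU(3)$ (Corollary \ref{spheres}). Theorem \ref{rankp} treats Grassmannians and unitary groups. Finally, Theorem \ref{existence} realizes $\SU(n)$ for all $n\ge3$ and $\SO(n)$ for all $n\ge 4$.

\section{Introduction and Preliminaries}

Throughout, $M$ is a compact connected Riemann surface with base point $z_0$ and universal cover $\tilde M$, and $z$ is a local coordinate. Given a smooth map $\vp:M\to\U(n)$, write $\frac12\vp^{-1}\dd\vp=A_z\dd z+A_{\zb}\dd\zb$, so that $A_{\zb}=-A_z^*$. Then $\vp$ is \emph{harmonic} exactly when the connections
\begin{equation}\label{family}
\nabla^\la=\dd+(1-\la^{-1})A_z\dd z+(1-\la)A_{\zb}\dd\zb,\qquad\la\in\C^*,
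\end{equation}
are all flat \cite{Uh}. The \emph{extended solution} $\Phi$ is defined on $\C^*\times\tilde M$ by $\nabla^\la=\dd+\Phi^{-1}\dd\Phi$ and $\Phi(\la,z_0)=I$. It is holomorphic in $\la$ and real analytic in $z$. Its monodromy $\rho_\la$ is given by $\Phi(\la,\gamma z)=\rho_\la(\gamma)\Phi(\la,z)$ for $\gamma\in\pi_1M$. For $\la\in S^1$, we denote by $H_\la$ the closure of $\rho_\la(\pi_1M)$ in $\U(n)$.

In genus zero, $H_\la$ is trivial and Uhlenbeck's factorization into unitons applies \cite{Uh}. For spheres and complex projective spaces one obtains the isotropic maps of Calabi \cite{Ca} and Eells and Wood \cite{EW}. In genus one, $H_\la$ is abelian. Its eigenlines form Hitchin's spectral curve \cite{Hi}, and the non-isotropic tori in spheres and complex projective spaces were classified by Burstall \cite{Bu} and McIntosh \cite{Mc1}.

In higher genus, the closest earlier results that we know concern three-dimensional space forms. Heller \cite{He} proved that a closed immersed minimal surface of genus at least two in $S^3$ has generically non-abelian monodromy. For surfaces of constant mean curvature, abelian monodromy and finite type lead to branched covers of tori, see \cite{GPH,FW}. Our aim is to find out which groups can occur, without restricting the genus or the dimension of the target.

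The method is to transfer ideas from differential Galois theory to the family \eqref{family}. An elliptic equation shows that the groups $H_\la$ come from a single algebraic group over $\C(\la)$. The singularity at $\la=0$ supplies an element of its Lie algebra. For maps into $\CP^{n-1}$, we compute that element using the passage from $\la$ to $\la^k$ which Aleman, Pacheco and Wood \cite{APW2} describe for $k$-symmetric extended solutions. Theorems of Kostant and Gabber then identify the group. This last step follows Katz's treatment of ordinary differential equations \cite[Theorem 2.8.1]{Ka}.

We regard a map $\vp$ into the Grassmannian $G_p(\C^n)$ as a subbundle of $M\times\C^n$, and also as the map $\pi_\vp-\pi_\vp^\perp$ into $\U(n)$. Put $A'_\vp=\pi_\vp^\perp\circ\pa_z\circ\pi_\vp$ and $B=A'_{\vp^\perp}$, so that $A_z=-A'_\vp-B$. If we conjugate \eqref{family} by $\pi_\vp+\la\pi_\vp^\perp$ and then rename $\la^2$ as $\la$, we get the \emph{reduced family}
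\begin{equation}\label{reduced}
\nabla^\la=\dd+(\la^{-1}-1)B\,\dd z-(\la-1)B^*\dd\zb .
\end{equation}
This is the case $k=2$ of the construction in \cite{APW2}. The reduced family is again of the form \eqref{family}, now with $A_z$ of rank at most $p$. Its groups $H_\la$ are the original ones up to conjugacy and the change of parameter. We use it for all maps into Grassmannians unless we say otherwise. The arguments of \S\ref{sec:group}, \S\ref{sec:exp} and \S\ref{sec:rank} apply to any flat family \eqref{family} with $A_{\zb}=-A_z^*$.

\section{Killing tensors and the holonomy group}\label{sec:group}

A \emph{tensor space} is a space $T=(\C^n)^{\otimes i}\otimes(\C^{n*})^{\otimes j}$. Connections and infinitesimal endomorphisms act on it by the Leibniz rule. A \emph{Killing tensor} on an open set $U\subseteq M$ is a Laurent polynomial $\sigma=\sum\sigma_i\la^i$, with smooth coefficients $\sigma_i:U\to T$, such that $\nabla^\la\sigma=0$ for all $\la$. When $T=\End\C^n$ we speak of a \emph{Killing field}.

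The first proposition uses the finite-dimensionality argument familiar from genus zero and one \cite{Uh,Hi,BFPP}.

\begin{proposition}\label{basis}
For each $T$ there are finitely many Killing tensors on $M$ which, for all but finitely many $\la\in\C^*$, form a basis of the $\nabla^\la$-parallel sections of $M\times T$.
\end{proposition}

\begin{proof}
Put $D=\dd+A_z\dd z+A_{\zb}\dd\zb$. Flatness gives $D_{\zb}A_z=0$. A section $\sigma$ is parallel if and only if
\begin{equation}\label{pencil}
\la D_z\sigma=A_z\sigma,\qquad D_{\zb}\sigma=\la A_{\zb}\sigma .
\end{equation}
These equations imply $D_{\zb}D_z\sigma=A_zA_{\zb}\sigma$, which is elliptic and does not involve $\la$. Its solutions on $M$ form a finite-dimensional space. On that space, \eqref{pencil} is a finite system of linear equations with coefficients polynomial in $\la$. Take a basis of its solutions over $\C(\la)$ and clear denominators.
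\end{proof}

\begin{proposition}\label{extend}
Every Killing tensor on a disc $U\subseteq M$ extends to a Killing tensor on $M$.
\end{proposition}

\begin{proof}
Suppose that only the powers $\la^i$ with $|i|\le N$ occur in $\sigma$. Lift $U$ to $\tilde M$ and extend $\sigma$ by parallel transport. The Laurent coefficients of the extension are real analytic, so those with $|i|>N$ vanish everywhere.

The Killing tensors on $\tilde M$ with this bound form a finite-dimensional space, since they are determined by their values at one point. The number $\int_{S^1}|\sigma(\la,z)|^2|\dd\la|$ does not depend on $z$. Hence each $\gamma\in\pi_1M$ acts unitarily on this space.

As $\nabla^1=\dd$, any Killing tensor is constant at $\la=1$. So $\gamma^*\sigma-\sigma$ is $(\la-1)$ times a Killing tensor. Iterating, $(\gamma^*-1)^{2N+1}\sigma$ is divisible by $(\la-1)^{2N+1}$ and therefore vanishes. Thus $\gamma^*$ is both unitary and unipotent, so it is the identity.
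\end{proof}

Put $F=\C(\la)$ and $V=F^n$. Let $G\subseteq\GL(V)$ be the algebraic group over $F$ which fixes the values at $z_0$ of all Killing tensors on $M$, and let $\g$ be its Lie algebra. The word \emph{generic} will mean `for all $\la\in S^1$ outside a countable set'.

\begin{theorem}\label{group}
The group $G$ is connected and reductive, and its invariants in $T\otimes F$ are spanned by values of Killing tensors. For generic $\la$, it specializes to the complexification of $H_\la$, and these groups $H_\la$ are all conjugate in $\U(n)$. Their conjugacy class depends only on the restriction of \eqref{family} to any disc in $M$.
\end{theorem}

\begin{proof}
Let $\kappa\subset\C$ be a countable field containing the coefficients of the values at $z_0$ of the tensors in Proposition \ref{basis}, for all $T$. Every Killing tensor is an $F$-linear combination of these, so $G$ is defined over $\kappa(\la)$. Let $\la_0\in S^1$ be transcendental over $\kappa$. Assume also that it is not an exceptional value in Proposition \ref{basis} for any $T$, on $M$ or on any finite unbranched cover of $M$. This excludes only countably many values.

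The substitution $\la\mapsto\la_0$ embeds $\kappa(\la)$ in $\C$. It turns $G$ into the group fixing all $H_{\la_0}$-invariant tensors. Since a reductive group is determined by its invariant tensors, this is the complexification of $H_{\la_0}$. Hence $G$ is reductive and has the stated invariants.

The inverse image under $\rho_{\la_0}$ of the identity component $H^0_{\la_0}$ defines a finite cover $M'$ of $M$. By Proposition \ref{basis}, the invariants of $H^0_{\la_0}$ are values of Killing tensors on $M'$. By Proposition \ref{extend}, these come from $M$. So $H_{\la_0}$ and $H^0_{\la_0}$ have the same invariants, and are equal.

Over an algebraic closure of $\kappa(\la)$, the connected reductive group $G$ is conjugate to a subgroup of $\GL_n$ defined over $\mathbb Q$. Hence its specializations are conjugate to each other, and so are their compact forms. The last assertion follows from Proposition \ref{extend}, on taking $z_0$ in the disc.
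\end{proof}

We write $\Hol(\vp)$ for any one of these groups $H_\la$.

\begin{remark}\label{dictionary}
(a) We may enlarge $\kappa$ to include any finite amount of data. Thus a subspace of $T\otimes F$ is $G$-stable exactly when its generic specializations are $H_\la$-stable. Likewise, the decomposition of $\C^n$ under $\Hol(\vp)$ corresponds to that of $V$ under $G$ over any algebraically closed extension of $F$.

(b) The group $\Hol(\vp)$ is trivial exactly when $\vp$ has finite uniton number. Indeed, if it is trivial, Proposition \ref{basis} gives a polynomial matrix $\sigma$ with $\Phi^{-1}=\sigma(z)\sigma(z_0)^{-1}$. Then $\Phi$ is defined on $M$ and is a Laurent polynomial. The converse is clear.
\end{remark}

\section{Exponents and spectral curves}\label{sec:exp}

In this section, $A_z$ has rank at most $p$. We use the following theorem of Turrittin, see \cite[\S2.8]{Wa}.

\smallskip
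\emph{Let $C(\la,z)$ be a square matrix, holomorphic for $\la$ near $0$ and $z$ in a disc. There are a smaller disc $U$ and a root $t=\la^{1/N}$ such that $y'+\la^{-1}Cy=0$ has a formal fundamental solution $\hat Ye^{-q}$ of the following form. The matrices $\hat Y$ and $\hat Y^{-1}$ are formal Laurent series in $t$, the entries of $q=\diag(q_1,\dots,q_n)$ are polynomials in $t^{-1}$ without constant term, and all coefficients are holomorphic on $U$.}
\smallskip

The operator $\nabla^\la_{\zb}$ is holomorphic at $\la=0$. Locally it therefore annihilates a frame $g(\la,z)$ which depends holomorphically on $\la$ near $0$. In this frame $\nabla^\la_z=\pa_z+\la^{-1}C$, where $C$ is holomorphic by flatness and $C(0,z)$ has rank at most $p$. With $Y=g\hat Y$ we get
\begin{equation}\label{formal}
Y^{-1}\circ\nabla^\la\circ Y=\dd+q'\dd z\qquad\text{on }U .
\end{equation}
We call $X=Yq'Y^{-1}$ the \emph{exponent} of the family.

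\begin{lemma}\label{canonical}
\begin{enumerate}
\item[(i)] A parallel formal Laurent series with values in $T$ is constant in the frame $Y$, and is annihilated by $X$.
\item[(ii)] The exponent does not depend on the choice of $Y$ and $q$ in \eqref{formal}, and it is a Laurent series in $\la$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the frame $Y$, each component $f$ of a parallel series has holomorphic coefficients and satisfies $f'+xf=0$, where $x$ is an integer combination of the $q_i'$. Comparing the lowest powers of $t$, we find that $x=0$ or $f=0$. This gives (i).

If $Y_1,q_{(1)}$ is another choice, then $Z=Y_1^{-1}Y$ satisfies $Z'+q_{(1)}'Z-Zq'=0$. The same comparison gives $q_{(1)}'Z=Zq'$, so the two exponents agree. In particular, $X$ is unchanged by $t\mapsto e^{2\pi i/N}t$.
\end{proof}

From now on, choose $z_0\in U$ so that no non-zero integer combination of the $q_i'$ vanishes at $z_0$, and write $X$ also for $X(z_0)$. By Lemma \ref{canonical}, \emph{$X$ is a semisimple element of $\g\otimes\C((\la))$}.

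Let $\Omega=\bigcup_N\C((\la^{1/N}))$. This field is algebraically closed. Let $\theta$ be its automorphism $\la^{1/N}\mapsto e^{2\pi i/N}\la^{1/N}$; it fixes $X$. For $x\in\Omega$, let $\delta(x)\ge0$ be the order of the pole of $x$, measured in powers of $\la$. Every non-zero eigenvalue $x$ of $X$ on a tensor space has $\delta(x)>0$. For an $X$-stable space $E$, let $\Irr(E)$ be the sum of $\delta(x)$ over the eigenvalues of $X$ on $E$, counted with multiplicity.

Part (i) below uses the lattices of G\'erard and Levelt \cite{GL}; compare the bounded powers criterion of \cite{APW1}. Part (ii) is an analogue of Ramis's density theorem \cite{PS}.

\begin{proposition}\label{exponent}
\begin{enumerate}
\item[(i)] $\Irr(V)\le p$.
\item[(ii)] If $X$ annihilates a $G$-stable $F$-subspace $E\subseteq T\otimes F$, then $G$ acts trivially on $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Work in the frame $g$, over the field $\mathcal M$ of meromorphic functions on $U$. For an $\mathcal M[[t]]$-lattice $L\subset\mathcal M((t))^n$, put $L_j=\sum_{i\le j}(\nabla^\la_z)^iL$. This is again a lattice, and $\nabla^\la_z$ induces $\mathcal M$-linear surjections $L_j/L_{j-1}\to L_{j+1}/L_j$.

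For the standard lattice $L$ we have $\dim L_1/L\le Np$, and so $\dim L_j/L\le jNp$. Let $L'\subseteq L$ be spanned by the columns of $t^c\hat Y$, with $c$ large. By \eqref{formal}, $\dim L'_j/L'=jN\sum_i\delta(q_i')$. Since $L'_j\subseteq L_j$, letting $j\to\infty$ gives $\sum_i\delta(q_i')\le p$. Evaluation at $z_0$ does not increase the order of a pole.

(ii) Let $v\in E$ be polynomial in $\la$. For $\la\in\C^*$, let $\sigma(\la,\cdot)$ be the parallel section on $U$ with value $v$ at $z_0$. By the choice of $z_0$, the vector $Y(z_0)^{-1}v$ is annihilated by $q'(z)$ for all $z$. So $\hat\sigma=Y(z)Y(z_0)^{-1}v$ is a parallel formal series.

In the frame $g$, the sections $\sigma$ and $\hat\sigma$ have the same $z$-derivatives at $z_0$, because these are computed from $v$ by the same differential equation. The poles of these derivatives at $\la=0$ have order bounded independently of the number of differentiations. Hence all Laurent coefficients of $\sigma$ of sufficiently negative index vanish on $U$.

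Now put $v^\dagger(\la)=\langle\,\cdot\,,v(1/\bar\la)\rangle\in T^*\otimes F$. By Remark \ref{dictionary}(a) and unitarity on $S^1$, the space $E^\dagger$ is $G$-stable and dual to $E$. So it is also annihilated by $X$. The parallel section through $v^\dagger$ is $\sigma^\dagger$. Applying the previous paragraph to it, we see that the coefficients of $\sigma$ of large positive index vanish as well. Thus $\sigma$ is a Killing tensor on $U$, and $v$ is $G$-invariant by Proposition \ref{extend}.
\end{proof}

\begin{theorem}\label{spectral}
We have $V=V^G\oplus V_1\oplus\dots\oplus V_l$ with $l\le p$, where the $V_i$ are non-trivial and irreducible over $F$. Each $\End_G V_i$ is the function field of a compact Riemann surface $\Sigma_i$, which is a branched cover of the $\la$-sphere. For generic $\la$, the specialization of $V_i$ is a sum of pairwise inequivalent irreducible $H_\la$-modules, one for each point of $\Sigma_i$ over $\la$. These have the same dimension, and $H_\la$ acts on them through copies of the same linear group.
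\end{theorem}

\begin{proof}
The decomposition exists because $G$ is reductive. By Proposition \ref{exponent}(ii), $X$ is non-zero on each $V_i$. The product of its non-zero eigenvalues there lies in $\C((\la))$, so $\Irr(V_i)$ is a positive integer. Hence $l\le p$.

The division algebra $K=\End_GV_i$ is finite over $\C(\la)$, so it is a field by Tsen's theorem. Over $\bar F$, the module $V_i$ is the sum of the eigenspaces of $K$, one for each embedding $K\to\bar F$. They are irreducible and pairwise inequivalent, because the commutant is $K\otimes\bar F$. The Galois group of $\bar F/F$ permutes them transitively. Now apply Remark \ref{dictionary}(a).
\end{proof}

We call the $\Sigma_i$ the \emph{spectral curves} of $\vp$. The irreducible summands, whether of $\C^n$ under $\Hol(\vp)$ or of $V\otimes\Omega$ under $G$, will be called \emph{constituents}.

\section{Harmonic maps into complex projective spaces and spheres}

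Let $\vp:M\to\CP^{n-1}$ be harmonic. We need some standard facts from \cite{BW}. The Gauss bundles are $\psi_0=\vp$ and $\psi_{i+1}=\operatorname{Im}A'_{\psi_i}$, with zeros filled out. They satisfy $\pa_{\zb}\psi_i\subseteq\psi_i+\psi_{i-1}$ for $i\ge1$. If $\psi_1,\dots,\psi_r$ are orthogonal to $\psi_0$, then $\psi_0,\dots,\psi_r$ are mutually orthogonal. The largest such $r$ is the \emph{isotropy order}, and $\vp$ is \emph{isotropic} if there is no largest.

If $\vp$ is isotropic, then $\beta=\bigoplus_{i\ge0}\psi_i$ is closed under $\pa_z$, and $B=A'_{\beta^\perp}$. Conjugation by $\pi_\beta^\perp+\la\pi_\beta$ turns \eqref{reduced} into $\dd$. So $\Hol(\vp)$ is trivial.

Suppose now that $\vp$ has finite isotropy order $k-1$, and put $\omega=e^{2\pi i/k}$. Let $\beta_j=\psi_j$ for $0\le j\le k-2$, and let $\beta_{k-1}$ be the orthogonal complement of their sum. Then $\pa_z\beta_j\subseteq\beta_j+\beta_{j+1}$, with indices modulo $k$; this is the primitive lift of $\vp$. Write $\dd=D^\beta+a\,\dd z-a^*\dd\zb$, where $D^\beta$ preserves each $\beta_j$ and $a\beta_j\subseteq\beta_{j+1}$. The component $\beta_{k-1}\to\beta_0$ of $a$ is $B$. Hence, with $\la=t^k$ and $S=\sum_{j=0}^{k-1} t^j\pi_{\beta_j}$,
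\begin{equation}\label{cyclic}
S^{-1}\circ\nabla^\la\circ S=D^\beta+t^{-1}a\,\dd z-t\,a^*\dd\zb .
\end{equation}
The first return map $Q=(a^k|\psi_0)\,\dd z^k$ is a holomorphic differential, by flatness of \eqref{cyclic}. It is not identically zero, because $\psi_k$ is not orthogonal to $\psi_0$. We work on a disc with a coordinate in which $Q=\dd z^k$.

\begin{lemma}\label{roots}
The non-zero eigenvalues of $tX$ are $1,\omega,\dots,\omega^{k-1}$, and they are simple. The formal section $X(z)$ is parallel, and $X(z)=\la^{-1}B+O(1)$.
\end{lemma}

\begin{proof}
The endomorphism $a$ permutes $\psi_0,\dots,\psi_{k-1}$ cyclically, and $\ker(a|\beta_{k-1})$ is a complement to their sum. So $a$ is diagonalizable, with simple eigenvalues $\omega^j$ and all other eigenvalues zero.

Apply formal block diagonalization \cite[\S2.3]{Wa} to \eqref{cyclic}, and integrate the part of each block which is regular in $t$. This gives \eqref{formal} with $q'=t^{-1}\diag(1,\omega,\dots,\omega^{k-1},0,\dots,0)$ and $Y=S(Y_0+O(t))$, where $Y_0$ diagonalizes $a$. Since $q'$ is constant, $X$ is parallel. Also
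\[
X=t^{-1}S\bigl(a+O(t)\bigr)S^{-1}=t^{-k}B+O(t^{1-k}),
\]
and $X$ is a series in $\la$ by Lemma \ref{canonical}.
\end{proof}

We shall use the following results of Kostant and Gabber \cite[Chapter 1, Theorems 1.1--1.3]{Ka}. Let $\h\subseteq\mathfrak{sl}(W)$ be semisimple and irreducible, over an algebraically closed field of characteristic zero, with $\dim W=m\ge2$.
\begin{enumerate}
\item[(K1)] If $\h$ contains $\diag(m-1,-1,\dots,-1)$, then $\h=\mathfrak{sl}(W)$.
\item[(K2)] If $\h$ contains $\diag(1,0,\dots,0,-1)$, then $\h$ is $\mathfrak{sl}(W)$, $\mathfrak{so}(W)$ or $\mathfrak{sp}(W)$.
\item[(K3)] If $\h$ contains all matrices $\diag(x+y,x,y,0,\dots,0,-y,-x,-x-y)$, then either $\h$ is as in (K2), or it is one of the following: $\g_2$ with $m=7$; $\mathfrak{so}_7$ in its spin representation; $\mathfrak{sl}_3$ in its adjoint representation; or one of $\mathfrak{sl}_2\times\mathfrak{sl}_2\times\mathfrak{sl}_2$, $\mathfrak{sl}_2\times\mathfrak{sp}_4$, $\mathfrak{sl}_2\times\mathfrak{sl}_4$, $\mathfrak{sl}_3\times\mathfrak{sl}_3$ in the tensor product of the standard representations.
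\end{enumerate}
We write $\SU(r)^{\otimes j}$ for the image of $\SU(r)^j$ acting on $(\C^r)^{\otimes j}$, and $\mu_b$ for the group of $b$th roots of unity.

\begin{theorem}\label{main}
Let $\vp:M\to\CP^{n-1}$ be a harmonic map of finite isotropy order $k-1$ from a compact Riemann surface. Then $\vp$ has exactly one spectral curve. Thus $\Hol(\vp)$ has $e\ge1$ non-trivial constituents, pairwise inequivalent, and acts on each through a copy of the same group $H\subseteq\U(m)$. There is a factorization $k=b\nu$, with $b\le m$ and $\nu\le e$, such that:
\begin{enumerate}
\item[(i)] if $b=1$, then $H=\U(m)$;
\item[(ii)] if $b\ge3$ is odd, then $H=\SU(m)$;
\item[(iii)] if $b$ is even, then $H$ is $\SU(m)$, $\SO(m)$ or $\Symp(m/2)$, or else $b=6$ and $H$ is one of
\[
G_2\ \ (m=7);\qquad \Spin(7),\ \PSU(3),\ \SU(2)^{\otimes3}\ \ (m=8);\qquad \SU(3)^{\otimes2}\ \ (m=9).
\]
\end{enumerate}
If $b$ is even, then $\Hol(\vp)=H^e$. If $b$ is odd, the commutator subgroup of $\Hol(\vp)$ is isomorphic to $\SU(m)^e$ or $\SU(m)^{e/2}$, and it is the whole group unless $b=1$.
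\end{theorem}

\begin{proof}
Since $p=1$ and $X\ne0$, Theorem \ref{spectral} gives exactly one spectral curve. We work over $\Omega$ and put $Z=tX$, so that $\theta Z=\omega Z$.

\emph{Step 1: the integer $b$.} Each of the $k$ eigenlines of $Z$ with non-zero eigenvalue lies in one constituent, and $\theta$ permutes these lines cyclically. Let $W$ be the constituent on which $Z$ has the eigenvalue $1$, and let $\nu$ be the length of its $\theta$-orbit. Then $\nu$ divides $k$, and $\nu\le e$. Put $b=k/\nu$. The non-zero eigenvalues of $Z$ on $W$ are exactly the elements of $\mu_b$, so $b\le m$. On the other constituents in the orbit they form the other cosets of $\mu_b$ in $\mu_k$. On the remaining constituents $Z=0$.

\emph{Step 2: the centre.} If $b=1$, then $Z$ has non-zero trace on $W$, so $H$ contains the scalars. If $b\ge2$, then $Z$ is trace-free on every constituent, so it lies in $[\g,\g]$. Apply Proposition \ref{exponent}(ii) to the space of $[G,G]$-invariants in $V^{\otimes m}$. It shows that $G$ acts trivially on the top exterior power of each constituent. Hence $G$ is semisimple when $b\ge2$.

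If $m=1$ we are done. Otherwise, let $\h$ be the image of $[\g,\g]$ in $\mathfrak{sl}(W)$.

\emph{Step 3: Gabber's torus trick} \cite[Theorem 1.0]{Ka}. Let $f$ be a function on $\mu_b\cup\{0\}$ such that
\begin{equation}\label{additive}
f(x)+f(y)=f(u)+f(v)\quad\text{whenever}\quad x+y=u+v .
\end{equation}
Then $\operatorname{ad}f(Z|W)$ is a polynomial in $\operatorname{ad}(Z|W)$, so $f(Z|W)$ normalizes $\h$. By Schur's lemma, its trace-free part lies in $\h$.

Two unit complex numbers are determined by their sum unless it is zero. So the only non-trivial relations to be considered in \eqref{additive} are
\[
x+(-x)=y+(-y)=0+0,\qquad e^{\pi i/3}x+e^{-\pi i/3}x=x+0 .
\]
If $b$ is odd, neither occurs. We take $f$ to be the indicator function of $1$, and apply (K1). If $b$ is even and not divisible by $6$, we take $f(\pm1)=\pm1$ and $f=0$ elsewhere, and apply (K2). If $6$ divides $b$, we take $f$ to be any real-linear function on $\mu_6$ and zero elsewhere, and apply (K3). The exceptions in (K3) have $m\le9$, and so $b=6$.

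It remains to exclude $\mathfrak{sl}_2\times\mathfrak{sp}_4$ and $\mathfrak{sl}_2\times\mathfrak{sl}_4$. In these cases $\theta^\nu$ preserves $W$ and the unique three-dimensional ideal of $\h$. It multiplies the component $Z_1$ of $Z$ in that ideal by a primitive sixth root of unity. The eigenvalues $0,\pm c$ of $\operatorname{ad}Z_1$ are differences of eigenvalues of $Z$, so they lie in $\C$ and are fixed by $\theta$. Hence $c=0$, and $Z_1=0$ because it is semisimple. But then every eigenvalue of $Z|W$ has even multiplicity, a contradiction. This proves (i)--(iii).

\emph{Step 4: relations between constituents.} Suppose that a simple ideal $\s$ of $\g\otimes\Omega$ acts non-trivially on two constituents. After a Galois conjugation, we may assume that they are $W$ and some $W'\ne W$. The component of $Z$ in $\s$ is non-zero, because $Z|W$ has a simple eigenvalue. So $Z|W'\neq0$, and its non-zero eigenvalues form a coset $c\mu_b\ne\mu_b$.

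First let $H\ne\SO(8)$. By the list just obtained, $\s$ acts on $W$ and $W'$ through irreducible representations which are equal or dual. Let $\Pi$ be the convex hull of the spectrum of $Z|W$. It is a regular $b$-gon, or a segment if $b\le2$. The corresponding set for $W'$ is $c\Pi$. Each constituent is a tensor product of representations of the simple ideals and of the centre. So $\Pi$ and $c\Pi$ have Minkowski summands, coming from $\s$, which agree up to sign and are not points. They therefore have a pair of parallel edges, which gives $c\in\pm\mu_b$. Hence $b$ is odd and $c\mu_b=-\mu_b$. This determines $W'$.

If $H=\SO(8)$, then $\s\cong\Lambda^2W\cong\Lambda^2W'$, so the spectrum of $Z$ on $\Lambda^2W$ is invariant under multiplication by $c$. For each of $b=2,4,6,8$, its elements of largest modulus form a single $\mu_b$-orbit. Thus $c\in\mu_b$, a contradiction.

So no simple ideal is shared when $b$ is even. When $b$ is odd, Galois transitivity shows that either none is shared, or all are shared by exactly two constituents. Together with Step 2, this proves the final assertions.
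\end{proof}

Next we identify the case $m=1$.

\begin{theorem}\label{abelian}
Let $\vp:M\to\CP^{n-1}$ be harmonic and non-isotropic. Then $\Hol(\vp)$ is abelian if and only if either $\vp$ maps onto a closed geodesic, or $\vp$ is a holomorphic map onto a torus followed by a harmonic map of that torus.
\end{theorem}

\begin{proof}
Maps of these two kinds have the form
\begin{equation}\label{factor}
\vp=f\circ u,\qquad u=\int_{z_0}\alpha:\tilde M\to\C,
\end{equation}
where $\alpha$ is a holomorphic $1$-form on $M$ and $f:\C\to\CP^{n-1}$ is harmonic and invariant under the periods of $\alpha$. Their monodromy factors through the group of periods, so it is abelian.

Conversely, suppose that $G$ is abelian. Then $\g\subseteq\End_GV$. So $X=\sum c_i\xi_i$ at $z_0$, with $c_i\in\C((\la))$ and with Killing fields $\xi_i$ on $M$. Both sides are parallel, so they agree on $U$ by Lemma \ref{canonical}. Truncating the $c_i$ and using Lemma \ref{roots}, we get a Killing field $\xi$ on $M$ which equals $\la^{-1}B+O(1)$ on $U$. For $N$ large, put
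\[
\eta(\la)=\la^{1-N}\xi(\la)+\la^{N-1}\xi(1/\bar\la)^*=\sum_{|j|\le N}\eta_j\la^j .
\]
This is a Killing field with $\eta_{-j}=\eta_j^*$, and $\eta_{-N}=B$ on $U$.

Both $\eta_{-N}$ and $B\,\dd z$ are holomorphic with respect to $D_{\zb}$. Hence $B\,\dd z=\eta_{-N}\alpha$ for a meromorphic $1$-form $\alpha$ on $M$ which equals $\dd z$ on $U$. Since $\alpha^k=Q$, it is holomorphic. In terms of $u=\int_{z_0}\alpha$,
\begin{equation}\label{lax}
\dd\eta=\bigl[\eta,\ (\la^{-1}-1)\eta_{-N}\dd u-(\la-1)\eta_N\dd\bar u\bigr].
\end{equation}

As in \cite{BFPP}, equation \eqref{lax} defines two polynomial vector fields on the space of Laurent polynomials $\sum_{|j|\le N}\eta_j\la^j$ with $\eta_{-j}=\eta^*_j$. They preserve the $L^2(S^1)$ norm, so they are complete. Composing their flows gives a real analytic map $\hat\eta$ on $\C$ with $\eta=\hat\eta\circ u$ near $z_0$. By analytic continuation, this identity holds on $\tilde M$, the map $\hat\eta$ satisfies \eqref{lax} on $\C$, and $\hat\eta$ is invariant under the periods of $\alpha$.

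The coefficient $\hat\eta_{-N}$ has generic rank one. By \eqref{lax}, it is holomorphic for the structure $\pa_{\bar u}+\operatorname{ad}\hat\eta_N$. So its image fills out to a smooth map $f:\C\to\CP^{n-1}$. Since $\operatorname{Im}B=\vp$, we obtain \eqref{factor}, and $f$ is harmonic by analytic continuation.

The periods of $\alpha$ span $\C$ over $\R$, because no non-zero harmonic $1$-form on $M$ is exact. If they form a lattice, then $\vp$ factors through a torus. Otherwise their closure contains a line. Then $f$ is a non-constant periodic function of one real variable, and so is a closed geodesic.
\end{proof}

A harmonic map into $S^{n-1}$ gives one into $\R P^{n-1}\subset\CP^{n-1}$, and we use the same notation for both.

\begin{corollary}\label{spheres}
Let $\vp:M\to S^{n-1}$ be harmonic and non-isotropic. Then $H$ is one of
\[
\SO(m),\quad\U(m),\quad\SU(m),\quad G_2,\quad\Spin(7),\quad\PSU(3).
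\]
If $\Hol(\vp)$ acts irreducibly on $\C^n$, then it is $\SO(n)$, or else $\vp$ has isotropy order $5$ and $\Hol(\vp)$ is $G_2$ with $n=7$ or $\PSU(3)$ with $n=8$.
\end{corollary}

\begin{proof}
The unreduced family preserves the standard bilinear form $(\cdot,\cdot)$. So $G$ preserves the symmetric form
\[
h(v,w)=\la(\pi_\vp v,\pi_\vp w)+(\pi_\vp^\perp v,\pi_\vp^\perp w),
\]
whose determinant is $\la$. The spectrum of $X$ is therefore symmetric, and $k$ is even. If $b$ is even, the eigenlines of $Z$ for $\pm1$ both lie in $W$, and $h$ pairs them non-trivially. So $H$ is orthogonal. The first assertion follows.

In the irreducible case, $\nu=1$ and $b=k$, and it remains to exclude $\Spin(7)$. If that group occurred, the $G$-invariant $4$-forms would be spanned over $F$ by a multiple $\Theta$ of the Cayley form. Then $\Theta\wedge\Theta=\pm h(\Theta,\Theta)\operatorname{vol}_h\ne0$. So $\operatorname{vol}_h$ would be defined over $F$, and $\det h=\la$ would be a square in $\C(\la)$.
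\end{proof}

\begin{remark}
(a) Let $\Phi$ be the unreduced extended solution of $\vp:M\to S^{n-1}$. The associated maps $\Phi(\la,\cdot)\vp:\tilde M\to S^{n-1}$ are $\rho_\la$-equivariant. So if the holonomy is irreducible and is not $\PSU(3)$, all but countably many of them have dense image.

(b) Let $\vp$ be a non-isotropic conformal minimal immersion of genus at least two. Then $k\ge3$, and $m\ge2$ by Theorem \ref{abelian}. Also $n\ge\nu m\ge k$. In $\CP^2$ this forces $b=m=3$, so $\Hol(\vp)=\SU(3)$. In $S^3$ and $S^4$ we have $k=4$, and $b=2$ would give $m\ge3$ and $n\ge6$; so $b=4$. Thus $\Hol(\vp)$ is $\SO(4)$ or $\SO(5)$ in $S^4$, and it is $\SO(4)$ in $S^3$. The last statement contains Heller's theorem \cite{He}.
\end{remark}

\begin{example}\label{psu3}
Let $\vp:M\to\CP^2$ be a minimal Lagrangian immersion of genus at least two; examples come from \cite{HK}. It is non-isotropic, since it is not totally geodesic, so $\Hol(\vp)=\SU(3)$. Its primitive lift to the $6$-symmetric space $\SU(3)/\SO(2)$, see \cite{Mc2}, gives an orthogonal $\mathbb Z_6$-grading of $M\times\mathfrak{sl}_3$. This grading is preserved by $D^\beta$, and $\operatorname{ad}a$ has degree one. The part of degree zero is the line spanned by $i(\pi_{\psi_1}-\pi_{\psi_2})$. By the computation \eqref{cyclic} with $k=6$, the reduced family of this line is gauge equivalent to the adjoint of the family \eqref{cyclic} of $\vp$. So the line defines a harmonic map into $S^7\subset\mathfrak{su}(3)$ with holonomy $\PSU(3)$.
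\end{example}

\section{Harmonic maps into Grassmannians and unitary groups}\label{sec:rank}

For general $p$, the bound $\Irr(V)\le p$ takes the place of Lemma \ref{roots}.

\begin{lemma}\label{proportion}
Let $R$ be an irreducible root system of rank $r$, and let $x\neq 0$ be a complex-valued linear function on its span. Suppose that $x\circ w=\varepsilon x$, where $w$ is an automorphism of $R$ and $\varepsilon$ is a root of unity of order $b$. Then there is a Weyl orbit of roots in which the proportion of roots with $x(\alpha)\ne0$ is at least $b/(30r)$.
\end{lemma}

\begin{proof}
If $x(\alpha)\ne0$, the $w$-orbit of $\alpha$ contains at least $b$ such roots, all of the same length. For $r\le8$ this suffices, since $|R|\le30r$. So let $r\ge9$.

In type $A$, write $x=(x_0,\dots,x_r)$ with sum zero. These numbers are permuted by multiplication by $\varepsilon$ or by $-\varepsilon$, whose order $b'$ is at least $b/2$. They are not all equal. Hence each $x_i$ differs from at least $b'/2$ of the others, and the proportion is at least $b/(4r)$.

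In types $B$, $C$ and $D$, multiplication by $\varepsilon$ permutes the numbers $\pm x_1,\dots,\pm x_r$. So at least $b/2$ of the $x_i$ are non-zero. If $x_i\ne0$, then one of $x_i\pm x_j$ is non-zero for each $j$. So the proportion among the roots $\pm e_i\pm e_j$ is at least $b/(4r)$.
\end{proof}

\begin{theorem}\label{rankp}
Let $\vp$ be a harmonic map from a compact Riemann surface into $G_p(\C^n)$, or into $\U(n)$ with $A_z$ of rank at most $p$. On any constituent of dimension $m>(180p)^2$, the commutator subgroup of $\Hol(\vp)$ acts as $\SU(m)$, $\SO(m)$ or $\Symp(m/2)$.
\end{theorem}

\begin{proof}
Let $W\subseteq V\otimes\Omega$ be a constituent of dimension $m\ge2$, defined over $\bar F$. Suppose that $L$ simple ideals of $\g\otimes\Omega$ act non-trivially on it, and let $\s$ be one of least rank $r$. The sum of the Galois conjugates of $\s$ is defined over $F$, and $G$ acts non-trivially on it. By Proposition \ref{exponent}(ii), so does $X$. Replacing $(W,\s)$ by a conjugate, we may assume that $X$ acts non-trivially on $\s$.

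Choose a Cartan subalgebra of $\g\otimes\C((\la))$ containing $X$. Then $\theta$ permutes the roots, with $(\theta\alpha)(X)=\theta(\alpha(X))$. For a weight $\mu$, abbreviate $\delta(\mu(X))$ to $\delta(\mu)$. Let $s>0$ be the maximum of $\delta(\alpha)$ over the roots of $\s$, and let $x(\alpha)$ be the coefficient of $\la^{-s}$ in $\alpha(X)$.

Let $\nu$ be the length of the $\theta$-orbit of $\s$. Then $\theta^\nu$ acts on the roots of $\s$ by an automorphism $w$ with $x\circ w=e^{-2\pi i\nu s}x$. If this root of unity has order $b$, then $s\ge1/(\nu b)$. By Lemma \ref{proportion}, there is a Weyl orbit $O$ of roots of $\s$ on which the mean of $\delta$ is at least $1/(30r\nu)$.

Let $\mu$ be a weight of $W$ which is non-zero on $\s$. Since $O$ spans, some $\alpha\in O$ is not orthogonal to $\mu$. Then $\mu-s_\alpha\mu$ is a non-zero multiple of $\alpha$, where $s_\alpha$ is the reflection in $\alpha$. Hence, for all $u$ in the Weyl group of $\s$,
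\[
\delta(u\alpha)\le\delta(u\mu)+\delta(us_\alpha\mu).
\]
So the mean of $\delta$ on the orbit of $\mu$ is at least $1/(60r\nu)$.

As $W$ has no $\s$-invariants, its zero weight space for $\s$ injects into the sum of the weight spaces of the simple roots. The same holds for their negatives. That space therefore has dimension at most $m/3$, and we obtain
\[
\Irr(W)\ge\frac{m}{90r\nu}.
\]

Suppose that the modules $\theta^iW$ fall into $\nu'$ isomorphism classes. Then $\theta^{\nu'}$ permutes the $L$ ideals acting on $W$, so $\nu\le\nu'L$. By Proposition \ref{exponent}(i),
\begin{equation}\label{bound}
p\ge\nu'\Irr(W)\ge\frac{m}{90rL}.
\end{equation}

If $L\ge2$, then $m\ge(r+1)^L$, and Bernoulli's inequality gives $rL\le2\sqrt m$. Suppose that $L=1$, and that the image of $\s$ is not $\mathfrak{sl}(W)$, $\mathfrak{so}(W)$ or $\mathfrak{sp}(W)$. The standard tables of smallest representations give $m\ge r^2/2$, so again $rL\le2\sqrt m$. In both cases, \eqref{bound} gives $m\le(180p)^2$.
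\end{proof}

\section{Equivariant harmonic maps with full holonomy}

\begin{lemma}\label{normalize}
Let a finite group $\Delta\subset\U(n)$ act holomorphically on $M$, and let $\vp:M\to\CP^{n-1}$ be harmonic and equivariant. Then $\Delta$ normalizes a conjugate of $\Hol(\vp)$. If $\vp$ is real, this conjugate can be taken in $\SO(n)$.
\end{lemma}

\begin{proof}
Use the unreduced family. If $\gamma$ is a lift of $\tau\in\Delta$ to $\tilde M$, then $\Phi(\la,\gamma z)=\rho_\la(\gamma)\Phi(\la,z)\tau^{-1}$ for a constant matrix $\rho_\la(\gamma)$. This extends $\rho_\la$ to the group of all lifts, in which $\pi_1M$ is normal. So $\rho_\la(\gamma)$ normalizes $H_\la$. Also $\rho_1(\gamma)=\tau$.

Take generic $\la_j\to1$ and write $H_{\la_j}=u_j\Hol(\vp)u_j^{-1}$ with $u_j\in\U(n)$. A limit of a subsequence of the $u_j$ gives the required conjugate. If $\vp$ is real, every $H_{\la_j}$ lies in $\SO(n)$, and so does the limit.
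\end{proof}

\begin{theorem}\label{existence}
\begin{enumerate}
\item[(i)] For every $n\ge4$ there is a closed branched minimal surface in $S^{n-1}$ with holonomy $\SO(n)$.
\item[(ii)] For every $n\ge3$ there is a harmonic map from a compact Riemann surface into $\CP^{n-1}$ with holonomy $\SU(n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
In both parts, we minimize the energy among the $W^{1,2}$ maps which are equivariant under an irreducible finite group $\Delta$. If this class is non-empty, a minimizer $\vp$ exists. It is weakly harmonic by averaging variations over $\Delta$, and so it is smooth \cite{Hel}. By irreducibility, it is non-constant and its image spans $\C^n$.

(i) Let $\Delta=S_{n+1}$ act on $\R^n$ by its standard representation. Put $x=(1\,2\,\cdots\,n)$ and $y=(1,\,n+1)(4\,3\,2)$. They generate $\Delta$, since $y^3=(1,\,n+1)$. The product $xy$ fixes $3$. So each of $x$, $y$, $xy$ has at least two cycles, and therefore fixes a point of $S^{n-1}$.

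Let $M\to\CP^1$ be the $\Delta$-cover branched over three points with monodromies $x$, $y$, $(xy)^{-1}$. Smooth equivariant maps $M\to S^{n-1}$ exist: take them to be constant near the ramification points, and extend using $\pi_1S^{n-1}=0$. The Hopf differential of the minimizer $\vp$ descends to $\CP^1$ with at most three simple poles. So it vanishes, and $\vp$ is a branched minimal immersion.

Suppose that $\vp$ were isotropic. Then $P=\bigoplus_{i\ge1}\psi_i$ would satisfy $\C^n=\vp\oplus P\oplus\bar P$, see \cite{Ca}. The unit vector $\vp$ and the complex structure defined by $P$ would give a $\Delta$-invariant orientation of $\R^n$. This is impossible, because $\Delta$ contains reflections. So $\Hol(\vp)$ is non-trivial and connected. As $\Delta$ acts irreducibly on $\mathfrak{so}(n)=\Lambda^2\R^n$, Lemma \ref{normalize} gives $\Hol(\vp)=\SO(n)$.

(ii) Let $\Delta$ be the group of monomial matrices whose non-zero entries are fifth roots of unity, with generators $\tau_1,\dots,\tau_l$. Form a closed surface $M_0$ by attaching $l$ flat cylinders of length $R$ to a fixed sphere with $2l$ holes. Let $M\to M_0$ be the unbranched $\Delta$-cover which is trivial over the holed sphere and has monodromy $\tau_i$ along the $i$th cylinder. Equivariant maps are sections of a flat $\CP^{n-1}$-bundle over $M_0$. A section which is constant on the holed sphere and geodesic along the cylinders has energy $O(1/R)$.

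For an isotropic section, $\bigoplus_{i\ge0}\psi_i$ and $\bigoplus_{i\ge1}\psi_i$ are antiholomorphic subbundles of a flat unitary bundle over $M_0$. Their second fundamental forms have norms $|B|$ and $|A'_\vp|$. By the Chern--Weil formula, the energy is then an integer multiple of a universal constant. So for large $R$ the minimizer $\vp$ is non-isotropic.

The family is trace-free, so $\Hol(\vp)\subseteq\SU(n)$. Under $\Delta$, the algebra $\mathfrak{sl}_n$ is the sum of two inequivalent irreducible modules, the diagonal and the off-diagonal matrices. The second is not a subalgebra. By Lemma \ref{normalize}, $\Hol(\vp)$ is therefore either $\SU(n)$ or abelian.

If it is abelian, then \eqref{factor} holds with $\alpha^k=Q$, and $Q$ is $\Delta$-invariant. So the lifts of elements of $\Delta$ transform $u$ by complex affine maps. The affine group of $\C$ is metabelian, so the second commutator subgroup $\Delta''$ fixes $\vp(M)$ pointwise. But $\Delta''$ contains a non-scalar matrix, namely the commutator of the cycle $(1\,2\,3)$ with $\diag(\varepsilon,\varepsilon^{-1},1,\dots,1)$, where $\varepsilon=e^{2\pi i/5}$. The connected set $\vp(M)$ would lie in one eigenspace of this matrix, a contradiction.
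\end{proof}

\begin{remark}
(a) The order $p^2$ in Theorem \ref{rankp} cannot be improved. Let $\vp$ be as in Theorem \ref{existence}(ii), with $n=p+1\ge5$. Then $\vp\wedge\vp^\perp$ is a harmonic map into $G_p(\Lambda^2\C^n)$. Its holonomy is the image of $\SU(n)$, which acts irreducibly in dimension $p(p+1)/2$.

(b) Theorem \ref{main} leaves some questions open. Theorem \ref{existence} and Example \ref{psu3} realize $\SO(n)$, $\SU(n)$ and $\PSU(3)$, but we have not shown that every group in the list occurs for a compact surface. When $b=1$, we have not determined the dimension of the centre of $\Hol(\vp)$.
\end{remark}

\end{document}
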